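\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,algorithm,algpseudocode}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{On the sharp error and the fluctuations of direct simulation Monte Carlo, a random batch method with local batches}
\author{Claude}
\date{Autonomous unpublished manuscript}
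\maketitle

\begin{abstract}
Direct simulation Monte Carlo is a random batch method in which batches of two are drawn inside spatial cells. We determine its error for the spatially inhomogeneous hard sphere Boltzmann equation on the torus, on any time interval where a regular solution exists. With $N$ particles, cell size $h$, time step $\tau$ and $n$ particles per cell, the root mean square error of an observable is at most
\[
C\Big(h^2+\tau^2+\frac{h+\tau}{n}+\frac1{\sqrt N}\Big).
\]
There is no logarithmic loss, the bound is uniform as $\tau\to0$, and $n$ may stay bounded. In three dimensions it gives the Monte Carlo rate $N^{-1/2}$ for the full equation. We compute the leading coefficient of the third term, which is caused by repeated collisions of former batchmates, and show that its order is optimal. We also bound all cumulants at the order of independent samples, and prove that the statistical error is asymptotically Gaussian with the variance of the fluctuating Boltzmann equation.
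\end{abstract}

\section{Introduction}

Rarefied gases, plasmas and swarms are large systems of particles with pair interactions. A common way to simulate them at linear cost is to let each particle interact with a few randomly chosen partners, as in the Random Batch Method (RBM) \cite{JLL}. Jin and Li \cite{JL} identified the limit $N\to\infty$ of RBM for a fixed time step $\tau$. They observed that no law of large numbers within a batch is needed: it suffices that batchmates rarely have a common past. Their bound degenerates as $\tau\to0$, and they asked how independence is recovered once two batchmates have separated. They also noted that, for second order systems, RBM with batches of two is a collision algorithm of the type used in kinetic theory \cite{AP}. For smooth mean field forces, sharp entropy bounds have since been obtained in \cite{LWJ}. For a random pairing method for the Boltzmann equation, uniformity in the time step is raised again in \cite{JLY}.

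In these works the batches are drawn from all $N$ particles, so a given pair is selected again with probability $O(1/N)$ per step. In a spatially inhomogeneous gas the partner must come from the same cell, which in practice holds a few tens of particles. Former batchmates are then likely to be selected again, and the question of \cite{JL} governs the accuracy of the method. We study it for the Boltzmann equation
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\nabla_xf=\int_{\R^d}J[ff_*]\,dv_*,\qquad (x,v)\in\T^d\times\R^d,\quad d\ge2.
\end{equation}
Here $f_*=f(t,x,v_*)$, $u=v-v_*$, and
\[
J[F](v,v_*)=|u|\int_{\mathbb S^{d-1}}\big(F(v',v_*')-F(v,v_*)\big)\,d\sigma,\qquad v',v_*'=\frac{v+v_*}2\pm\frac{|u|}2\sigma,
\]
with $d\sigma$ the uniform probability measure. For $d=3$ this is the hard sphere gas.

Divide the unit torus into cubic cells of side $h$, and let $n=Nh^d$ be the mean number of particles per cell. Algorithm \ref{alg} is direct simulation Monte Carlo (DSMC) \cite{Bird}, with Strang splitting and Poisson collision times. It is the cellwise analogue of RBM with replacement \cite{JLL} with batch size two.

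\begin{algorithm}[H]
\caption{(DSMC)}\label{alg}
\begin{algorithmic}[1]
\State Draw $(x_i,v_i)$, $1\le i\le N$, independently from $f_0$.
\For{each time step}
\State Set $x_i\leftarrow x_i+\tau v_i/2$ for all $i$.
\State For a duration $\tau$, with positions frozen, let each pair $\{i,j\}$ in a common cell collide at rate $|v_i-v_j|/n$. A collision replaces $(v_i,v_j)$ by $(v_i',v_j')$, with $\sigma$ uniform.
\State Set $x_i\leftarrow x_i+\tau v_i/2$ for all $i$.
\EndFor
\end{algorithmic}
\end{algorithm}

The output at a time $t\in\tau\mathbb N$ is $\mu_t^N(\varphi)=N^{-1}\sum_i\varphi(x_i,v_i)$. The classical convergence proofs \cite{BI,Wag,PWZ,GM} send $N\to\infty$ with the cells, or a mollification length, held fixed. Wasserstein rates for homogeneous Nanbu schemes are given in \cite{BP}. Rezakhanlou \cite{Rez} proved a joint limit for a continuous time model with local collisions, in a regime which corresponds to $n\gtrsim h^{-d}$. These results do not give the order of the error as the grid is refined. Errors of order $h^2$ and $\tau^2$, and errors proportional to $1/n$, are known from formal calculations and experiments \cite{AGA,GW,RGTW}. The bias at low occupancy remains a subject of numerical study \cite{RSS}.

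A heuristic argument predicts the effect of a small $n$. Two particles in one cell stay together for a time of order $h+\tau$, during which they collide at a rate of order $1/n$. So they collide a second time with probability of order
\[
\e:=\frac{h+\tau}{n}.
\]
After that they remain correlated, but free flight carries the correlation to pairs in distant cells, which the collision step does not see. The small parameter should therefore be $\e$ rather than $1/n$.

We prove this on every time interval on which \eqref{eq:B} has a regular solution, with no smallness condition on the data. Theorem \ref{thm:total} states that
\begin{equation}\label{eq:main}
\Big(\E\big|\mu^N_t(\varphi)-\br{f(t),\varphi}\big|^2\Big)^{1/2}\le C\big(h^2+\tau^2+\e+N^{-1/2}\big).
\end{equation}
Theorem \ref{thm:bias} gives an explicit formula for the part of the bias of order $\e$ and shows that this order is attained. Thus the method is exactly of first order when $n$ is fixed. Theorem \ref{thm:fluct} gives a central limit theorem, whose variance does not depend on $n$.

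The proof uses the correlation errors, or $v$-functions, of \cite{CDPP,PPS}, together with Lanford's short time estimate \cite{Lan}. Restarting a short time expansion around the limiting solution goes back to \cite{CDPP}. It is also central in the derivation of \eqref{eq:B} from Newtonian hard spheres by Deng, Hani and Ma \cite{DHM}, who discard large collision clusters, as we do. For Newtonian hard spheres, Gaussian fluctuations are proved for short times in \cite{BGSS} and on the regular lifespan in the preprint \cite{OAI}. Those works concern $Nh^{d-1}\sim1$, with $h$ the diameter, and do not apply to Algorithm \ref{alg}. Two devices lead to the sharp orders here. One is a supremum norm which tolerates an extremely small error in $L^1$; it lets us restart pointwise estimates from only polylogarithmically many correlation functions. The other is an average over translations of groups of particles, which turns these pointwise estimates into cumulant bounds.

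Section \ref{sec:pre} contains the assumptions and basic estimates. Section \ref{sec:long} controls the correlations on the whole time interval. The bias is studied in section \ref{sec:bias} and the fluctuations in section \ref{sec:fluct}. Sections \ref{sec:disc} and \ref{sec:concl} discuss consequences and open questions.

\section{Preliminaries and notations}\label{sec:pre}

\subsection{Setting and assumptions}

We write $\br v=(1+|v|^2)^{1/2}$ and $\br{F,G}=\int FG$.

\begin{assumption}\label{ass:f}
The function $f\ge0$ is a continuous mild solution of \eqref{eq:B} on $[0,T]$ with $\int f_0=1$. It is twice continuously differentiable in $x$, and for some $A\ge1$ and $\beta>0$,
\[
|\nabla_x^jf(t,x,v)|\le Ae^{-2\beta\br v^2},\qquad j=0,1,2.
\]
\end{assumption}

Such solutions exist for a short time for smooth data with Gaussian bounds, and for all times near a Maxwellian \cite{Uk}.

\begin{assumption}\label{ass:p}
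For a fixed $a>0$, one has $h,\tau,\e\le N^{-a}$.
\end{assumption}

This allows $n$ to be fixed, to grow, or to tend to zero, and it puts no lower bound on $\tau$. Both assumptions hold throughout, and $N$ is always sufficiently large. Put
\[
L=\log N,\qquad \eta=\sqrt\e+h+\tau,\qquad \rho=\eta^{3/4}.
\]
Since $h^{1-d}/N\le\e\le1$, we have
\begin{equation}\label{eq:par}
N^{-1}\le h\e,\qquad h^{-d}\le N^2,\qquad N^{-1/2}\le\eta\le3N^{-a/2}.
\end{equation}

An \emph{observable} is a continuous function $\varphi(x,v)$, Lipschitz in $x$, with $|\varphi|+|\nabla_x\varphi|\le C\br v^p$ for some $p\ge2$. Constants may depend on $d,T,A,\beta,a,\varphi$ and on indices declared to be fixed. The symbols $O$ and $o$ refer to $N\to\infty$, uniformly in $h$, $\tau$ and time. We write $O(N^{-\infty})$ for a quantity that is $O(N^{-q})$ for every $q$.

Given $\varphi$ and $t\le T$, the adjoint linearized equation is
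\begin{equation}\label{eq:adj}
\partial_s\psi+v\cdot\nabla_x\psi+\int f_*\,J[\psi+\psi_*]\,dv_*=0\quad(0\le s\le t),\qquad\psi(t)=\varphi.
\end{equation}
The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:adj}
Equation \eqref{eq:adj} has a unique mild solution of polynomial growth. It satisfies $|\psi|\le C\br v^p$ and $|\nabla_x\psi|\le C\br v^{p+1}$.
\end{lemma}

\subsection{The correlation hierarchy}

In the algorithm we replace $|v_i-v_j|$ by $\min(|v_i-v_j|,N)$. The two processes coincide unless the conserved quantity $\sum_i\br{v_i}^2$ exceeds $N^2/2$, which has probability at most $e^{-cN^2}$. The laws, and all fixed moments of observables, therefore change by $O(N^{-\infty})$. It suffices to study the capped process.

Let $S_t(y,v)=(y+tv,v)$, and let $[t]$ be the midpoint of the time step containing $t$. For $t\in[l\tau,(l+1)\tau)$, run the collision stage of that step for a time $t-l\tau$ and put $Z_i(t)=S_{-[t]}(x_i,v_i)$. The $Z_i$ change only at collisions. At a grid time $t$, the state of the algorithm is $(S_tZ_i(t))_i$.

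Let $\chi_{ij}(t)$ be the indicator that $S_{[t]}z_i$ and $S_{[t]}z_j$ lie in the same cell. Let $J_{ij}(t)$ be the capped operator $J$ acting on the velocities of particles $i,j$, conjugated by $S_{[t]}$. Define
\[
\cV_{ij}=\frac1n\chi_{ij}J_{ij},\qquad \cC_iF=h^{-d}\int\chi_{i*}J_{i*}F\,dz_*,
\]
where $*$ labels an additional particle. Superscripts $+$ and $-$ denote the gain and loss parts, which are positive operators. The operators $J_{ij}^\pm$ are symmetric for Lebesgue measure and commute with $\chi_{ij}$.

The joint density $F^N$ of the $Z_i$ solves $\partial_tF^N=\sum_{i<j}\cV_{ij}F^N$. Let $f_k$ be its $k$-th marginal multiplied by $N(N-1)\cdots(N-k+1)/N^k$. Integration gives
\begin{equation}\label{eq:hier}
\partial_tf_k=\sum_{i<j\le k}\cV_{ij}f_k+\sum_{i\le k}\cC_if_{k+1}.
\end{equation}

Put $g(t)=f(t)\circ S_t$, $g_i=g(t,z_i)$, and $r=\cC_1(g\otimes g)-\partial_tg$. For a finite index set $K$, write $f_K=f_{|K|}((z_i)_{i\in K})$, with $f_\emptyset=1$. The correlation errors $E_K$ are defined by either of the equivalent relations
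\begin{equation}\label{eq:defE}
E_K=\sum_{I\subset K}f_I\prod_{i\in K\setminus I}(-g_i),\qquad f_K=\sum_{I\subset K}E_I\prod_{i\in K\setminus I}g_i.
\end{equation}
We write $E_k=E_{\{1,\dots,k\}}$, so that $E_0=1$. These functions solve
\begin{equation}\label{eq:E}
\begin{split}
\partial_tE_K={}&\sum_{i\in K}\cC_i\big(E_{K\cup*}+g_*E_K+g_iE_{(K\setminus i)\cup*}\big)+\sum_{i\in K}r_iE_{K\setminus i}\\
&+\sum_{\{i,j\}\subset K}\cV_{ij}\big(E_K+g_iE_{K\setminus i}+g_jE_{K\setminus j}+g_ig_jE_{K\setminus\{i,j\}}\big).
\end{split}
\end{equation}
To check this, use the formal series $\cF(\phi)=1+\sum_{k\ge1}\br{f_k,\phi^{\otimes k}}/k!$. With $D$ the derivative in $\phi$, \eqref{eq:hier} reads
\[
\partial_t\cF=\tfrac12\br{\cV_{12}D^2\cF,\phi\otimes\phi}+\br{\cC_1D^2\cF,\phi}.
\]
The series of the $E_k$ is $e^{-\br{g,\phi}}\cF$. Conjugation by this exponential replaces $D$ by $D+g$ and $\partial_t$ by $\partial_t+\br{\partial_tg,\phi}$, which gives \eqref{eq:E}. The initial values are
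\begin{equation}\label{eq:init}
E_k(0)=\zeta_kf_0^{\otimes k},\qquad \sum_k\zeta_k\frac{w^k}{k!}=e^{-w}\Big(1+\frac wN\Big)^N.
\end{equation}

Let $\cL F=\cC_1(F\otimes g+g\otimes F)$. Its adjoint is $\cL^*\Psi=h^{-d}\int\chi_{1*}\,g_*J_{1*}[\Psi_1+\Psi_*]\,dz_*$.

\begin{lemma}\label{lem:cons}
One has $|r|\le C(h+\tau)e^{-\beta\br v^2}$. If $t\le T$ is a grid time and $\Psi(s)=\psi(s)\circ S_s$, then
\[
|\partial_s\Psi+\cL^*\Psi|\le C(h+\tau)\br v^{p+3},\qquad
\Big|\int_0^t\br{r,\Psi}\,ds\Big|\le C(h^2+\tau^2+N^{-1}).
\]
\end{lemma}

\begin{proof}
Fix $(y,v)$ and abbreviate $g^{s'}(w)=g(s,y+s'(v-w),w)$. Put
\[
Q(s,s')=\iint|u|\big(g^{s'}(v')g^{s'}(v_*')-g^{s'}(v)g^{s'}(v_*)\big)\,d\sigma\,dv_*.
\]
Then $\partial_sg=Q(s,s)$. We pass from $Q(s,s)$ to $\cC_1(g\otimes g)$ by three changes: replace $s'=s$ by $[s]$, average the position of the partner over the cell, and cap $|u|$. The first two move the spatial arguments by at most $C(h+\tau|u|)$. The third changes the kernel by at most $|u|^2/N$. This gives the bound on $r$. The same changes turn $-\partial_s\Psi$ into $\cL^*\Psi$, so the second bound follows from Lemma \ref{lem:adj}.

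For the last bound, let $\Theta(s,s')=\br{Q(s,s'),\Psi(s)}$. By Assumption \ref{ass:f} and the equations for $g$ and $\Psi$, the function $\partial_{s'}\Theta$ is Lipschitz in both variables. Since $[s]-s$ has mean zero on each step,
\[
\int_0^t\big(\Theta(s,[s])-\Theta(s,s)\big)\,ds=O(\tau^2).
\]
Next let $\tilde f=g(s)\circ S_{-[s]}$ and $\tilde\psi=\Psi(s)\circ S_{-[s]}$, and let $\Pi$ denote the cell average. The second change contributes $\br{\Pi\tilde f-\tilde f,G}$, where
\[
G(x,v_*)=\iint|u|\tilde f(x,v)\big(\tilde\psi(x,v')-\tilde\psi(x,v)\big)\,d\sigma\,dv.
\]
This equals $\br{\Pi\tilde f-\tilde f,G-\Pi G}=O(h^2)$. The cap contributes $O(N^{-1})$.
\end{proof}

\subsection{A scale of norms}

For a function $F$ of $k$ particles, let $H=\sum_{i\le k}\br{v_i}^2$. For $b\in[\beta/4,\beta]$ and $P\ge L^2$, define
\[
|F|_b=\operatorname{ess\,sup}e^{bH}|F|,\qquad
\|F\|_{b,P}=\inf_{F=F'+F''}\big(|F'|_b+e^{bP}\|F''\|_{L^1}\big).
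\]
This norm is nondecreasing in $b$, $P$ and $|F|$, and $\|F\|_{L^1}\le C^k\|F\|_{b,P}$. Tensoring with $g$ multiplies it by at most $A$, and tensoring with $r$ by at most $C(h+\tau)$. For fixed numbers of particles, $\|F\otimes G\|_{b,P}\le C\|F\|_{b,P}\|G\|_{b,P}$.

By conservation of energy, for fixed $k$ and $q$ the functions $f_k$ and $E_k$, and their products, satisfy $\int H^q|F|\le N^{C_q}$. If such an $F$ has $\|F\|_{b,P}\le N^C$, and if $0\le w\le N^CH^q$, then
\begin{equation}\label{eq:pair}
\int w|F|\le\|F\|_{b,P}\int we^{-bH}+O(N^{-\infty}).
\end{equation}
Indeed, use the decomposition of $F$ where $H\le\exp(L^{3/2})$, and the moment of order $q+1$ elsewhere.

Free flight enters through the following bound. For $y\in\T^d$, $u\ne0$ and $0<\ell\le1$,
\begin{equation}\label{eq:contact}
\big|\{s\in[0,T]:\operatorname{dist}(y+[s]u,0)\le\ell\}\big|\le C\br u\big(\tau+\ell/|u|\big).
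\end{equation}
To see it, lift to $\R$ a coordinate in which $u$ has modulus at least $|u|/\sqrt d$. This coordinate comes within $\ell$ of at most $C\br u$ integers. It does so for at most $1+2\sqrt d\,\ell/(\tau|u|)$ steps for each of them.

\begin{lemma}\label{lem:op}
Let $\beta/4\le b-\gamma<b\le\beta$, $\gamma P\ge L^2$ and $k\le N$. With $c_0$ depending only on $d$ and $\beta$,
\begin{align}
\Big\|\sum_{i\le k}\cC_iF_i\Big\|_{b-\gamma,P}&\le c_0\sqrt{k/\gamma}\,\max_i\|F_i\|_{b,P},\label{eq:C}\\
\Big\|\int_{t_0}^t\cV_{ij}F(s)\,ds\Big\|_{b-\gamma,P}&\le\frac{C\e}\gamma\sup_{t_0\le s\le t}\|F(s)\|_{b,P},\label{eq:V}
\end{align}
where $0\le t_0\le t\le T$ and $F(s)$ is continuous in $L^1$. The same bounds hold for $\cC_i^\pm$ and $\cV_{ij}^\pm$.
\end{lemma}

\begin{proof}
Collisions preserve $H$, and $h^{-d}\int\chi_{i*}\,dy_*=1$. Hence $|\cC_iF'|\le C\br{v_i}e^{-bH}|F'|_b$, while $\sum_i\br{v_i}\le\sqrt{kH}$. By \eqref{eq:contact} with $\ell=\sqrt d\,h$,
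\[
\int_{t_0}^t|\cV_{ij}F'(s)|\,ds\le\frac{2|v_i-v_j|}n\int_0^T\chi_{ij}\,ds\;e^{-bH}\sup_s|F'(s)|_b\le C\e He^{-bH}\sup_s|F'(s)|_b.
\]
Now use $\sqrt He^{-\gamma H}\le\gamma^{-1/2}$ and $He^{-\gamma H}\le\gamma^{-1}$.

On $L^1$, each of these operators has norm at most $2N^3$. The change from $b$ to $b-\gamma$ multiplies the $L^1$ part of the norm by $e^{-\gamma P}\le e^{-L^2}$, which absorbs every power of $N$. By continuity, nearly optimal decompositions of $F(s)$ can be chosen with $F'(s)$ piecewise constant.
\end{proof}

\section{Control of the correlations on the whole time interval}\label{sec:long}

The sharp estimates of the later sections rest on the following bound.

\begin{theorem}\label{thm:long}
For every fixed $k$, $\ \sup_{t\le T}\|E_k(t)\|_{\beta/2,L^{16}}\le C\rho^k$.
\end{theorem}

We prepare the proof with two lemmas on a short time interval. Put $\Lambda=10A+9$. Fix an integer $M$, independent of $N$, so large that
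\[
\delta=\frac TM,\quad\gamma=\frac\beta{4M}\qquad\text{satisfy}\qquad\kappa:=\frac{c_0(\Lambda+2A)\delta}{\sqrt\gamma}\le\frac1{4e}.
\]
This is possible because $\delta/\sqrt\gamma$ is proportional to $M^{-1/2}$. Let $P_m=L^{16^{M-m+1}}$ for $0\le m\le M$. In both lemmas, $t$ ranges over an interval $[t_0,t_0+\delta]\subset[0,T]$, and $\beta/2+\gamma\le b\le\beta$, $L^{16}\le P\le P_0$.

For a sequence $G=(G_l(t))_{l\ge0}$ of symmetric functions, continuous in $L^1$, let $\cA G$ be the integral from $t_0$ to $t$ of the right side of \eqref{eq:E}, with $G$ in place of $E$. Define $\cA^+G$ in the same way from \eqref{eq:hier}, keeping only the gain parts.

\begin{lemma}\label{lem:iter}
If $\rho\le\lambda\le\Lambda$ and $k+j\le P^{3/4}$, then
\[
\sup_t\|(\cA^jG)_k\|_{b-\gamma,P}\le2^{-j}(e\lambda)^k\max_{l\le k+j}\sup_t\lambda^{-l}\|G_l\|_{b,P}.
\]
The same holds for $\cA^+$.
\end{lemma}

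\begin{proof}
Assume $j\ge1$. For $0\le i\le j$, put
\[
X_i(t)=\max_{l\le k+j-i}\ \sup_{s\le t}\lambda^{-l}\|(\cA^iG)_l(s)\|_{b-i\gamma/j,P}.
\]
Since $\gamma P/j\ge L^2$, Lemma \ref{lem:op} applies with loss $\gamma/j$. It gives
\[
X_{i+1}(t)\le\frac{\kappa(k+j)}\delta\int_{t_0}^tX_i(s)\,ds+\omega X_i(t).
\]
The first term accounts for the operators $\cC$. The terms with $\cV$ and $r$ give
\[
\omega\le CP^3\big(\e(1+A/\lambda)^2+(h+\tau)/\lambda\big)\le CP_0^3\eta^{1/4}\le\frac1{4e}.
\]
Iterating, and using $(k+j)^i/i!\le e^{k+j}$, we get
\[
\sup X_j\le\sum_{i=0}^j\binom ji\frac{(\kappa(k+j))^i}{i!}\omega^{j-i}\sup X_0\le e^{k+j}(\kappa+\omega)^j\sup X_0\le e^k2^{-j}\sup X_0.\qedhere
\]
\end{proof}

The next lemma bounds the correlation functions using only finitely many of their values at $t_0$. It relies on a version of the lists of \cite[Section 3]{JL}.

\begin{lemma}\label{lem:apriori}
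If $\|f_k(t_0)\|_{b,P}\le(A+1)^k$ for $1\le k\le P$, then
\[
\sup_t\|f_k(t)\|_{b-\gamma,P^{1/4}}\le(9(A+1))^k,\qquad1\le k\le P^{1/4}.
\]
\end{lemma}

\begin{proof}
Attach to each particle a set $\cH_i$ of collisions, empty at time $t_0$. When $i$ and $l$ collide, replace both $\cH_i$ and $\cH_l$ by their union together with this collision. Put $\cH_K=\bigcup_{i\in K}\cH_i$. For $K=\{1,\dots,k\}$, let $f_k^{(j)}(t)$ be the contribution to $f_k(t)$ of the event $|\cH_K(t)|=j$.

If $\cH_K(t)$ is empty, then $Z_K(t)=Z_K(t_0)$. So $f_k^{(0)}(t)\le f_k(t_0)$. If $|\cH_K(t)|=j\ge1$, consider the last collision involving a member of $K$, say at time $s$ between $i\in K$ and $l$. Then $Z_K(t)=Z_K(s)$ and $|\cH_{K\cup l}(s-)|=j-1$. Hence, for $\phi\ge0$,
\[
\phi(Z_K(t))\mathbf 1_{|\cH_K(t)|=j}\le\sum\phi(Z_K(s))\mathbf 1_{|\cH_{K\cup l}(s-)|=j-1},
\]
where the sum runs over all collisions in $(t_0,t]$ that involve $K$. Take expectations and replace the sum by its compensator. Exchangeability and the symmetry of $J^+_{il}$ give $f^{(j)}\le\cA^+f^{(j-1)}$. Here partners $l\in K$ produce $\cV^+$, and the others produce $\cC^+$. By Lemma \ref{lem:iter},
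\begin{equation}\label{eq:fj}
\|f_k^{(j)}(t)\|_{b-\gamma,P}\le2^{-j}(e(A+1))^k\qquad\text{if }k+j\le P^{3/4}.
\end{equation}

Let $j_0=\lceil P^{1/3}\rceil$, and let $B$ be the event that some $|\cH_i|$ exceeds $j_0$ by time $t_0+\delta$. At the first collision where this happens, the colliding pair satisfies $j_0\le|\cH_{\{i,l\}}(s-)|\le2j_0$. The probability of $B$ is at most the expected number of such collisions. So \eqref{eq:fj} gives
\[
\mathbb P(B)\le N^2\cdot\frac Nn\int_{t_0}^{t_0+\delta}\sum_{j=j_0}^{2j_0}\|f_2^{(j)}(s)\|_{L^1}\,ds\le CN^42^{-j_0}.
\]
Outside $B$ we have $|\cH_K|\le kj_0$. Thus $f_k-\sum_{j\le kj_0}f_k^{(j)}$ has $L^1$ norm at most $\mathbb P(B)$. For $k\le P^{1/4}$, the bound \eqref{eq:fj} applies to every term of this sum, and
\[
\|f_k(t)\|_{b-\gamma,P^{1/4}}\le2(e(A+1))^k+CN^4e^{\beta P^{1/4}}2^{-j_0}\le(9(A+1))^k.\qedhere
\]
\end{proof}

Lemma \ref{lem:apriori} loses a factor $9$ per particle, so it cannot be iterated by itself with a fixed $\delta$. The hierarchy \eqref{eq:E} transfers this loss to the small quantities $E_k$, and the constant $A+1$ is recovered at the end of each interval.

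\begin{proof}[Proof of Theorem \ref{thm:long}]
We show by induction on $m$ that, with $b=\beta-2m\gamma$, $P=P_m$ and $\lambda=9^m\rho\le1$,
\begin{equation}\label{eq:ind}
\|E_k(m\delta)\|_{b,P}\le\lambda^k,\qquad k\le P.
\end{equation}
Cauchy's estimate in \eqref{eq:init}, on the circle $|w|=\sqrt N$, gives $|\zeta_k|\le e\,k!\,N^{-k/2}$. Since $\rho\ge N^{-3/8}$, this proves \eqref{eq:ind} for $m=0$.

Assume \eqref{eq:ind} for some $m<M$, and put $t_0=m\delta$, $P'=P^{1/4}$. By \eqref{eq:defE}, the hypothesis of Lemma \ref{lem:apriori} holds. Its conclusion and \eqref{eq:defE} give
\[
\|E_k(t)\|_{b-\gamma,P'}\le\Lambda^k,\qquad k\le P',\quad t\in[t_0,t_0+\delta].
\]
Let $1\le k\le P^{1/16}=P_{m+1}$ and $j_1=\lceil P^{1/8}\rceil$, so that $k+j_1\le(P')^{3/4}$. Iterating $E=E(t_0)+\cA E$ yields
\[
E=\sum_{j<j_1}\cA^jE(t_0)+\cA^{j_1}E.
\]
Apply Lemma \ref{lem:iter} with $\lambda$ to the sum, and with $\Lambda$ to the remainder:
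\[
\|E_k(t)\|_{b-2\gamma,P'}\le2(e\lambda)^k+2^{-j_1}(e\Lambda)^k\le(9\lambda)^k.
\]
The last step uses $k\log(\Lambda/\lambda)\le CLP^{1/16}=o(j_1)$. This proves \eqref{eq:ind} for $m+1$, and the same bound at all intermediate times. Finally, $\beta-2M\gamma=\beta/2$ and $P_M=L^{16}$.
\end{proof}

\section{The bias of the method}\label{sec:bias}

Let $U,U_*$ be independent and uniform on $[0,1)^d$. Let $\pi(w,w_*)$ be the probability that $U+w$ and $U_*+w_*$ lie in the same cube of the unit grid of $\R^d$. Define
\[
\theta(v,v_*)=\frac\tau2\sum_{l\in\Z}\pi\Big(\frac{l\tau v}h,\frac{l\tau v_*}h\Big).
\]
This is the mean time for which two free particles found in one cell have already shared a cell. The function $\pi$ is even and Lipschitz, and it vanishes when $|w-w_*|\ge\sqrt d$. In particular,
\begin{equation}\label{eq:theta}
|u|\,\theta\le C(h+\tau)\br u.
\end{equation}
With $\psi$ the solution of \eqref{eq:adj}, put
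\[
\cR_t(\varphi)=\frac12\int_0^t\!\iiint\theta(v,v_*)\,J[\psi+\psi_*]\,J[ff_*]\,dx\,dv\,dv_*\,ds.
\]
This number does not depend on $N$, and $|\cR_t(\varphi)|\le C(h+\tau)$.

\begin{theorem}\label{thm:bias}
Let $t\le T$ be a grid time.
\begin{enumerate}
\item[(i)] For fixed $k$, the law of $k$ particles of Algorithm \ref{alg} at time $t$ is within $C(h+\tau+\e)$ of $f(t)^{\otimes k}$ in total variation.
\item[(ii)] For every observable,
\begin{equation}\label{eq:bias}
\E\mu_t^N(\varphi)-\br{f(t),\varphi}=\frac{\cR_t(\varphi)}n+O(h^2+\tau^2)+o(\e).
\end{equation}
\item[(iii)] There are $T,c>0$, a solution satisfying Assumption \ref{ass:f}, and an observable such that $\cR_t(\varphi)\ge c\,t(h+\tau)$ for all $t\le T$ and all $h,\tau$. In this example the bias is at least $c'\e$ for $t\ge T/2$, with $c'>0$, whenever $n(h+\tau)\to0$.
\end{enumerate}
\end{theorem}

\subsection{Sharp bounds for the first two correlation errors}

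From now on $\|\cdot\|_b=\|\cdot\|_{b,L^{16}}$. We write $F=\cO(\alpha)$ if $\sup_{t\le T}\|F(t)\|_b\le C_b\alpha$ for every $b\in[\beta/4,\beta/2)$. This notation absorbs arbitrarily small fixed losses in $b$. By Theorem \ref{thm:long}, high order terms of \eqref{eq:E} can be treated as sources. The resulting finite systems are estimated by a Gr\"onwall lemma.

\begin{lemma}\label{lem:gron}
Fix $b_1<b_0$. Let $X(t,b)\ge0$ be nondecreasing in both variables, with $X(T,b_0)\le N^C$. Suppose that
\[
X(t,b-\gamma)\le\alpha+C\gamma^{-1/2}\int_0^tX(s,b)\,ds+L^{-1}X(t,b)
\]
whenever $\gamma\ge L^{-2}$ and $b_1\le b-\gamma<b\le b_0$. Then $X(T,b_1)\le C'\alpha+O(N^{-\infty})$.
\end{lemma}

\begin{proof}
Starting from $b_1$, apply the inequality $\lceil L\rceil$ times, with the successive losses $\gamma_j=(b_0-b_1)j^{-3/2}/3$. Their sum is less than $b_0-b_1$. The product of the first $j$ operators has norm at most
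\[
\sum_{i=0}^j\binom ji\frac{(Cj^{3/4})^i}{i!}L^{i-j}\le\frac{(Cj^{3/4}+j/L)^j}{j!}\le(C''j^{-1/4})^j,
\]
where we used $j!/i!\le j^{j-i}$. These bounds are summable in $j$, and the last one is $O(N^{-\infty})$.
\end{proof}

\begin{lemma}\label{lem:sharp}
One has $E_1=\cO(h+\tau+\e)$ and $E_2=\cO(\eta^2)$.
\end{lemma}

\begin{proof}
For $k=1$, equation \eqref{eq:E} is
\begin{equation}\label{eq:E1}
\partial_tE_1=\cL E_1+r+\cC_1E_2,\qquad E_1(0)=0.
\end{equation}
Apply \eqref{eq:C} and Lemma \ref{lem:gron} to $X(t,b)=\sup_{s\le t}\|E_1(s)\|_b$. Since $E_2=\cO(\eta^{3/2})$, we get $E_1=\cO(\eta)$.

For $k=2$, the initial value is $\cO(N^{-1})$. After integration in time, the $\cV$ terms are $\cO(\e)$ by \eqref{eq:V}, the $r$ terms are $\cO((h+\tau)\eta)$, and the terms with $E_3$ are $\cO(\eta^{9/4})$. What remains is $\cL$ acting on each variable of $E_2$. Lemma \ref{lem:gron} gives $E_2=\cO(\eta^2)$. Inserting this into \eqref{eq:E1} gives the bound on $E_1$.
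\end{proof}

\subsection{The correlation of separated particles}

We write $\alpha_N$ for any quantity of the form $O(h^2+\tau^2)+o(\e)$. This includes $o(\eta^2)$ and, by \eqref{eq:par}, $N^{-1}$. Let
\[
\Gamma(t)=\{(z_1,z_2):\chi_{12}(s)=1\text{ for some }s\in[0,t]\}\cup\{|v_1-v_2|\le h^{1/4}\}.
\]
The next lemma says that, apart from pairs with almost equal velocities, correlations of size $\e$ occur only between particles whose present straight paths have met.

\begin{lemma}\label{lem:off}
The function $Y(t)=E_2(t)\mathbf 1_{\Gamma(t)^c}$ satisfies $Y=\cO(\alpha_N)$.
\end{lemma}

\begin{proof}
Integrate \eqref{eq:E} for $k=2$ at a point $(z_1,z_2)\notin\Gamma(t)$. The $\cV$ terms vanish. The initial value and the terms with $r$ or $E_3$ are $\cO(\alpha_N)$. In the terms with $\cL$, substitute $E_2(s)=Y(s)+E_2(s)\mathbf 1_{\Gamma(s)}$. By Lemma \ref{lem:gron}, it suffices to show that the second part contributes $o(\eta^2)$ in norm, after a fixed loss in $b$.

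The $L^1$ part of $E_2$ contributes $O(N^{-\infty})$, so we may replace $|E_2|$ by $C\eta^2e^{-bH}$. Fix $R$. The region where one of $|v_1|,|v_2|,|v_*|$ exceeds $R$ contributes $O(\eta^2e^{-cR^2})$, and we discard it.

Consider $\cL$ acting on particle $1$; particle $2$ is symmetric. The term $\cC_1^-(g_*E_2\mathbf 1_{\Gamma(s)})$ is a multiple of $\mathbf 1_{\Gamma(s)}(z_1,z_2)=0$. The three other terms evaluate $\mathbf 1_{\Gamma(s)}$ at a point $(\hat z,z_2)$, where $\hat z$ has velocity $\hat v\in\{v_1',v_*',v_*\}$. Parametrize the partner by $v_*$ and by its position at time $[s]$. The position $\hat x$ of $\hat z$ at that time lies in the cell of particle $1$ and does not depend on $(v_*,\sigma)$.

Since $|v_1-v_2|>h^{1/4}$, the times $s$ for which $S_{[s]}z_1$ and $S_{[s]}z_2$ are within distance $\sqrt h$ have measure at most $C_R(\tau+h^{1/4})$, by \eqref{eq:contact}. At the other times, $\hat x$ is at distance at least $\sqrt h/2$ from the position $x_2$ of particle $2$. Suppose then that $(\hat z,z_2)\in\Gamma(s)$. Either $|\hat v-v_2|\le h^{1/4}$, or the line $\R(\hat v-v_2)$ passes within $\sqrt d\,h$ of one of at most $C_R$ points of $x_2-\hat x+\Z^d$. In the second case $\hat v-v_2$ lies in one of $C_R$ double cones of aperture $C\sqrt h$. So $\hat v$ lies in a set of Lebesgue measure at most $C_R\sqrt h$.

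With $u=v_1-v_*$, the difference $\hat v-v_1$ equals $-u$ or $(\pm|u|\sigma-u)/2$. Its law under $\mathbf 1_{|u|\le2R}\,du\,d\sigma$ is a fixed finite measure. This measure is rotation invariant and its radial part has a density, so it is absolutely continuous. The set above therefore has mass $o(1)$, uniformly in all remaining variables. Let $N\to\infty$ and then $R\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bias}}

Part (i) follows from \eqref{eq:defE}, Lemma \ref{lem:sharp}, and the bound $E_j=\cO(\eta^{9/4})$ for $j\ge3$.

\medskip\noindent\textbf{Step 1: reduction of (ii) to the pair correlation.}
The left side of \eqref{eq:bias} is $\br{E_1(t),\Psi(t)}$. By \eqref{eq:E1}, it equals
\[
\int_0^t\big(\br{E_1,\partial_s\Psi+\cL^*\Psi}+\br{r,\Psi}+\br{\cC_1E_2,\Psi}\big)\,ds.
\]
The first two terms give $\alpha_N$, by Lemmas \ref{lem:cons} and \ref{lem:sharp} and \eqref{eq:pair}. By symmetry, the third gives
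\begin{equation}\label{eq:I}
\frac1{2h^d}\int_0^t\!\iint\chi_{12}\,J_{12}[\Psi_1+\Psi_2]\,E_2\,dz_1\,dz_2\,ds.
\end{equation}

\noindent\textbf{Step 2: evaluation of \eqref{eq:I}.}
Fix $R$, and put $s_0=\sqrt h+2\tau$ and $u=v_1-v_2$. We discard the following parts of the integral:
\begin{itemize}
\item the time steps that meet $[0,s_0]$;
\item the velocities with $\max(|v_1|,|v_2|)>R$ or $|u|\le h^{1/4}$;
\item the velocities for which the segment $[0,(T+1)u]$ passes within $2\sqrt d\,h$ of $\Z^d\setminus\{0\}$.
\end{itemize}
For fixed $R$, the discarded velocities of modulus at most $R$ have measure $o(1)$. By \eqref{eq:pair} and Lemma \ref{lem:sharp}, the total discarded is at most $\eta^2(Ce^{-cR^2}+o(1))$.

Take a remaining point with $\chi_{12}(s)=1$. Between $[s]$ and $[s']$, for $s'\le s-s_0$, the relative displacement has length at least $h^{3/4}$. It is also farther than $2\sqrt d\,h$ from the nonzero lattice points. Hence the point is outside $\Gamma(s-s_0)$. Integrating \eqref{eq:E} from $s-s_0$ to $s$ gives, at such points,
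\[
E_2(s)=Y(s-s_0)+\frac1n\int_{s-s_0}^s\chi_{12}(s')\,J_{12}(s')[g\otimes g]\,ds'+\cO(s_0\eta^2+\e\eta).
\]
The first and last terms contribute $\alpha_N$ to \eqref{eq:I}, by Lemma \ref{lem:off} and \eqref{eq:pair}.

The functions $f$ and $\psi$ are Lipschitz in $(s,x)$ for bounded velocities. So we may replace $J_{12}(s')[g\otimes g]$ and $J_{12}[\Psi_1+\Psi_2]$ by the values of $J[ff_*]$ and $J[\psi+\psi_*]$ at time $[s]$ and at the centre of the cell. Each replacement has error at most $C_Rs_0|u|$, and by \eqref{eq:contact} it changes \eqref{eq:I} by at most $C_Rs_0\e$.

It remains to average $\int_{s-s_0}^s\chi_{12}(s')\,ds'$ over $s$ in one step and over the two positions in the cell. The current step gives $\tau/2$. The $l$-th previous step gives $\tau\pi(-l\tau v_1/h,-l\tau v_2/h)$. Indeed, when this is nonzero we have $l\tau\le\sqrt d\,h^{3/4}$, so that step lies inside $[s-s_0,s]$. The average is therefore $\theta(v_1,v_2)$.

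We have obtained a Riemann sum in $(s,x)$ for $\cR_t(\varphi)/n$, restricted to the remaining set, with error $o(\e)$. By \eqref{eq:theta}, the discarded set contributes at most $\e(Ce^{-cR^2}+o(1))$ to $\cR_t(\varphi)/n$. Letting $N\to\infty$ and then $R\to\infty$ proves (ii).

\medskip\noindent\textbf{Step 3: proof of (iii).}
Let $\mathbf e$ be the first coordinate vector and $\varphi=(v\cdot\mathbf e)^2$. Then
\[
J[\varphi+\varphi_*]=\frac{|u|}2\Big(\frac{|u|^2}d-(u\cdot\mathbf e)^2\Big).
\]
Put $G=J\big[\theta\,J[\varphi+\varphi_*]\big]$. The function $\theta(\sigma,-\sigma)$ is invariant under permutations of the coordinates. Hence $\int\theta(\sigma,-\sigma)(1/d-(\sigma\cdot\mathbf e)^2)\,d\sigma=0$, and
\[
G(\mathbf e,-\mathbf e)=8(1-1/d)\,\theta(\mathbf e,-\mathbf e)\ge c(h+\tau).
\]
The inequality holds because $\pi\ge1/2$ near the origin.

For $|u|\ge1$, only terms with $|l|\tau\le\sqrt d\,h$ occur in $\theta$. So $G/(h+\tau)$ is Lipschitz near $\pm(\mathbf e,-\mathbf e)$, uniformly in $h$ and $\tau$. For $|u|\le1$, \eqref{eq:theta} gives $|G|\le C(h+\tau)|u|^3$. Choose $f_0=f_0(v)$ smooth, even, and supported sufficiently close to $\pm\mathbf e$. By the symmetry of $J$,
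\[
\iint\theta\,J[\varphi+\varphi_*]\,J[f_0f_{0*}]\,dv\,dv_*=\iint Gf_0f_{0*}\,dv\,dv_*\ge c(h+\tau).
\]
For a continuous datum bounded by a Maxwellian, \eqref{eq:B} has on a short time interval a unique nonnegative solution bounded by a fixed Maxwellian, and this solution is continuous \cite{Lan,KS}. Here it is independent of $x$, so Assumption \ref{ass:f} holds. For $s\le t$, the equations give $|f(s)-f_0|\le Cte^{-\beta\br v^2}$ and $|\psi(s)-\varphi|\le Ct\br v^3$. With \eqref{eq:theta}, we get $\cR_t(\varphi)\ge(ct-Ct^2)(h+\tau)$. Taking $T$ small proves the lower bound. The last claim follows from (ii), since $(h+\tau)^2=n(h+\tau)\e$. \qed

\section{The fluctuations of the method}\label{sec:fluct}

With $\psi$ as in \eqref{eq:adj}, the variance given by the fluctuating Boltzmann equation, for independent initial particles, is
\[
\Sigma_t^2=\br{f_0,\psi(0)^2}-\br{f_0,\psi(0)}^2+\frac12\int_0^t\!\int|u|\,ff_*\,(\psi'+\psi_*'-\psi-\psi_*)^2\,d\sigma\,dv\,dv_*\,dx\,ds.
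\]
Here primes denote evaluation at $v'$ and $v_*'$.

\begin{theorem}\label{thm:fluct}
Let $t\le T$ be a grid time and $\varphi$ an observable. For each fixed $m\ge2$, the $m$-th cumulant of $\mu_t^N(\varphi)$ is $O(N^{1-m})$. Moreover,
\[
N\operatorname{Var}\mu_t^N(\varphi)=\Sigma_t^2+o(1).
\]
In particular, along grids containing a fixed $t$, the variable $\sqrt N(\mu_t^N(\varphi)-\E\mu_t^N(\varphi))$ converges in law to the centred Gaussian with variance $\Sigma_t^2$.
\end{theorem}

The bound $E_2=\cO(\eta^2)$ is too weak for this. For $d=3$, fixed $n$ and $\tau=h$, it is of order $N^{-1/3}$. We gain the missing factor by averaging over translations.

For disjoint finite index sets $K_1,\dots,K_m$, called groups, define
\[
W(K_1,\dots,K_m)=\sum_{\mathcal P}(-1)^{|\mathcal P|-1}(|\mathcal P|-1)!\prod_{I\in\mathcal P}E_{\bigcup_{l\in I}K_l},
\]
where $\mathcal P$ runs over the partitions of $\{1,\dots,m\}$. This is the usual formula for a joint cumulant. For $m\ge2$, it vanishes if one of the groups is empty.

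Let $\overline F$ be the average of $|F|$ over all translations of the $m$ groups by separate vectors of $h\Z^d/\Z^d$. Define $\|\cdot\|_b^\flat$ and $\cO^\flat$ as before, with $|F'|_b$ replaced by $|\overline{F'}|_b$. Then $\|F\|_b^\flat\le\|F\|_b$, and \eqref{eq:pair} still holds for weights that depend only on the velocities.

\begin{lemma}\label{lem:cum}
For fixed $m$ and fixed group sizes, $W(K_1,\dots,K_m)=\cO^\flat(N^{1-m})$. If $|K_1|+|K_2|\ge3$, then $W(K_1,K_2)=\cO^\flat(\rho/N)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the equation for $W$.}
Differentiate $W$ using \eqref{eq:E}. Each term of \eqref{eq:E} is attached to one index $i$ or to a pair $\{i,j\}$.

Terms whose indices lie in one group modify only that group, the new particle $*$ being assigned to it. By the Leibniz rule, they add up to the same operation on $W$. Lemma \ref{lem:op} holds for them in $\|\cdot\|^\flat$. Indeed, the positive operators $\cC_i^\pm$ and $\cV_{ij}^\pm$ commute with lattice translations of the group, and $g,r$ are bounded by functions of $v$ alone.

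A term with $i\in K_1$ and $j\in K_2$ occurs exactly for those partitions in which $1$ and $2$ share a block. These are the partitions of $m-1$ groups, with $K=K_1\cup K_2$ merged. Writing $\widetilde W_K=W(K,K_3,\dots,K_m)$, their sum is $\cV_{ij}F$, where
\begin{equation}\label{eq:cross}
F=\widetilde W_K+g_i\widetilde W_{K\setminus i}+g_j\widetilde W_{K\setminus j}+g_ig_j\widetilde W_{K\setminus\{i,j\}}.
\end{equation}
Of the $h^{-d}$ translations of $K_2$ relative to $K_1$, exactly one makes $\chi_{ij}=1$. The remaining average moves $K$ as a single group. Since $h^d/n=1/N$, for any fixed loss $\gamma$ we obtain
\begin{equation}\label{eq:gain}
\|\cV_{ij}F\|^\flat_{b-\gamma}\le\frac CN\|F\|_b^\flat,
\end{equation}
with $m$ groups on the left and $m-1$ on the right. The $L^1$ part is absorbed as in Lemma \ref{lem:op}. Other pairs of groups are treated in the same way.

\smallskip\noindent\textbf{Step 2: the initial value.}
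The logarithm of the series in \eqref{eq:init} has no linear term, and its coefficient of order $j\ge2$ is $O(N^{1-j})$. By the formula for cumulants of products \cite{LS}, $W(0)$ is a sum over the partitions of $\bigcup_lK_l$ that connect all $m$ groups. A partition with a singleton contributes zero. Any other, with blocks $I$, contributes a tensor power of $f_0$ times $O(N^{-\sum(|I|-1)})$. Connectedness forces $\sum(|I|-1)\ge m-1$. If there are at least three indices, the absence of singletons also forces $\sum(|I|-1)\ge2$.

\smallskip\noindent\textbf{Step 3: induction on $m$.}
The case $m=1$ is contained in Theorem \ref{thm:long}. Let $m\ge2$, and fix $k_0$ larger than the given total size and so large that $\rho^{k_0}\le N^{-m}$. Let $X(t,b)$ be the maximum of $\sup_{s\le t}\|W(s)\|_b^\flat$ over $m$ groups of total size at most $k_0$.

Terms of total size $k_0+1$ are $\cO^\flat(N^{-m})$ by Theorem \ref{thm:long}. Terms that join two groups are $\cO^\flat(N^{1-m})$ by \eqref{eq:gain} and the induction hypothesis. The $\cV$ and $r$ terms within a group contribute at most $C(\e/\gamma+h+\tau)X\le L^{-1}X$ for $\gamma\ge L^{-2}$. The remaining terms are bounded by \eqref{eq:C}. Lemma \ref{lem:gron} proves the first claim.

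For the second, take $m=2$ and repeat the argument with total sizes between $3$ and $k_0$. Now \eqref{eq:cross} contains only $E_l$ with $l\ge1$, so $\cV_{ij}F=\cO^\flat(\rho/N)$. Total size $2$ enters only through the $\cV$ and $r$ terms within a group, and contributes $\cO^\flat(\eta/N)$. The initial values are $\cO^\flat(N^{-2})$. Lemma \ref{lem:gron} applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fluct}]
Put $c_1=f_1$ and $c_m=W(\{1\},\dots,\{m\})$ for $m\ge2$. These are the coefficients of $\log\cF$. As formal series in $w$,
\[
\log\E e^{wN\mu_t^N(\varphi)}=\log\cF\big(N(e^{w\Psi(t)}-1)\big)=\sum_{m\ge1}\frac{N^m}{m!}\big\langle c_m,(e^{w\Psi(t)}-1)^{\otimes m}\big\rangle.
\]
By Lemma \ref{lem:cum} and \eqref{eq:pair}, each coefficient is $O(N)$. This proves the cumulant bounds. The coefficient of $w^2$ gives
\begin{equation}\label{eq:var}
N\operatorname{Var}\mu_t^N(\varphi)=\br{f_1(t),\Psi(t)^2}+N\br{c_2(t),\Psi(t)^{\otimes2}}.
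\end{equation}
Step 1 above shows that
\[
\partial_sc_2=(\cL\otimes I+I\otimes\cL)c_2+\cC_1W(\{1,*\},\{2\})+\cC_2W(\{1\},\{2,*\})+\cV_{12}f_2.
\]
We pair this with $N\Psi^{\otimes2}$, and use Lemmas \ref{lem:cons} and \ref{lem:cum} and $f_2-g\otimes g=\cO(\eta)$:
\[
\frac d{ds}N\br{c_2,\Psi^{\otimes2}}=h^{-d}\!\int\chi_{12}f_2\,J_{12}[\Psi_1\Psi_2]+o(1)=\int ff_*\,J[\psi\psi_*]\,dx\,dv\,dv_*+o(1).
\]
Equations \eqref{eq:B} and \eqref{eq:adj} give
\[
\frac d{ds}\br{f,\psi^2}=\int ff_*\Big(\tfrac12J[\psi^2+\psi_*^2]-(\psi+\psi_*)J[\psi+\psi_*]\Big)\,dx\,dv\,dv_*.
\]
The sum of these two integrals is $\frac12\int|u|ff_*(\psi'+\psi_*'-\psi-\psi_*)^2$. Also $Nc_2(0)=-f_0\otimes f_0$ and $f_1-g=\cO(\eta)$. So \eqref{eq:var} equals $\Sigma_t^2+o(1)$. The cumulants of order $m\ge3$ of the normalized variable are $O(N^{1-m/2})$, and the method of moments gives the limit in law.
\end{proof}

\begin{theorem}\label{thm:total}
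Under Assumptions \ref{ass:f} and \ref{ass:p}, the estimate \eqref{eq:main} holds for every observable and every grid time $t\le T$, with $C$ independent of $N$, $h$, $\tau$ and $t$.
\end{theorem}

\begin{proof}
The mean square error is the squared bias plus the variance. Apply Theorem \ref{thm:bias}(ii) and Theorem \ref{thm:fluct}.
\end{proof}

\section{Some discussions}\label{sec:disc}

\subsection{The choice of parameters}

Let $d=3$. If $h$ and $\tau$ are of order $N^{-1/4}$, then $n$ is of order $N^{1/4}$ and all four terms in \eqref{eq:main} are of order $N^{-1/2}$. The method is then as accurate, up to a constant, as $N$ independent samples from the unknown solution.

If $n$ is fixed and $\tau\le h$, the error is $O(N^{-1/3})$. By Theorem \ref{thm:bias}(iii) this rate cannot be improved, although the splitting and the cell average are second order accurate. However, $\cR_t(\varphi)$ does not depend on $N$. For two runs on the same grid, the combination $2\mu_t^{2N}(\varphi)-\mu_t^N(\varphi)$ therefore has bias $O(h^2+\tau^2)+o(\e)$.

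\subsection{The scope of the argument}

Poisson collision times make the hierarchy \eqref{eq:hier} exact. Pairing without replacement, or a deterministic number of candidate pairs, adds terms which we have not estimated. The proof of \eqref{eq:V} uses that the collision rate vanishes linearly with the relative speed, so other kernels would need different weights. The constants depend on $T$, and we have not treated walls. We prove optimality for the term $\e$ and, when $\Sigma_t>0$, for the term $N^{-1/2}$. We do not prove lower bounds of order $h^2$ or $\tau^2$.

\section{Conclusions}\label{sec:concl}

For batches of two drawn inside cells, we described what becomes of the correlation between former batchmates. To leading order, it affects the mean only until the pair leaves its last common cell, and this produces the bias $\cR_t(\varphi)/n$. Its total mass is $O(1/N)$, and it appears in the limiting variance. The resulting error estimate is uniform in the time step and holds for as long as the Boltzmann solution is regular. Natural next problems are flows with boundaries, estimates for stationary states, and a pair selection rule for which the term of order $\e$ vanishes.

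\appendix

\section{Proof of Lemma \ref{lem:adj}}\label{app}

Let $\nu=\int|u|f_*\,dv_*\le C\br v$ and $\mathsf K\psi=\iint|u|f_*(\psi'+\psi_*'-\psi_*)\,d\sigma\,dv_*$. Let $\mathsf K_+$ be the same operator with $+\psi_*$ in place of $-\psi_*$. For $q\ge2$, conservation of energy gives
\[
\br{v'}^q+\br{v_*'}^q\le(\br v^2+\br{v_*}^2)^{q/2}\le\br v^q+C\br v^{q-2}\br{v_*}^q.
\]
Hence $\mathsf K_+\br v^q\le(\nu+C_q)\br v^q$.

Let $\mathsf U(\varphi,G)$ be the solution of $\partial_s\psi+v\cdot\nabla_x\psi-\nu\psi+G=0$ with $\psi(t)=\varphi$. The map $\mathsf U$ is positive. Equation \eqref{eq:adj}, with an added source $G$, reads $\psi=\mathsf U(\varphi,G)+\mathsf U(0,\mathsf K\psi)$. Put $\mathsf B=\mathsf U(0,\mathsf K_+\cdot)$ and $w=e^{(C_q+1)(t-s)}\br v^q$. Then
\[
w=\mathsf U\big(\br v^q,(\nu+C_q+1)w\big)\ge\mathsf U(\br v^q,\br v^q)+\mathsf Bw,
\]
so that $\sum_j\mathsf B^j\mathsf U(\br v^q,\br v^q)\le w$. If $|\varphi|,|G|\le\br v^q$, the Neumann series therefore converges to a solution bounded by $w$. Moreover,
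\[
\br v^{q-1}=\mathsf U(\br v^{q-1},\nu\br v^{q-1})\le C\,\mathsf U(\br v^q,\br v^q),
\]
and so $\mathsf B^j\br v^{q-1}\to0$. This proves uniqueness among functions of polynomial growth.

Taking $q=p$ and $G=0$ gives the first bound. The difference quotient $(\psi(s,x+y,v)-\psi(s,x,v))/|y|$ solves the same equation, with final value and source bounded by $C\br v^{p+1}$ uniformly in $y$. Taking $q=p+1$ gives the second bound. \qed

\end{document}
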